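# The Havet–Reed–Stein–Wood conjecture holds asymptotically

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every graph with minimum degree at least $(2/3+o(1))k$ and maximum degree at least $(1+o(1))k$ contains every tree on $k$ vertices. There is no restriction on the degrees of the tree or on the order of the host graph. Both constants are best possible.

## 1. Introduction

Havet, Reed, Stein and Wood [3] conjectured that every graph $G$ with $\delta(G)\ge\lfloor 2k/3\rfloor$ and $\Delta(G)\ge k$ contains every tree $T$ with $k$ edges. Stars show that the second bound is needed. For the first, take two cliques of order slightly below $2k/3$ plus a universal vertex, and a tree with three equal branches.

The best previous results are the following.

- The conjecture holds if the maximum degree bound is replaced by a rapidly growing function of $k$ ([3], strengthened by Hyde and Reed [5]). It also holds if $2/3$ is replaced by a constant very close to $1$ [3].
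- Reed and Stein [9] proved it for large $k$ when $|G|=k+1$.
- Besomi, Pavez-Signé and Stein [1] proved it asymptotically when $|G|=O(k)$ and $\Delta(T)\le k^{1/49}$.
- Pokrovskiy, Versteegen and Williams [8] proved it for large $k$ when $\Delta(T)$ is bounded by a constant. They point out that their main tool, the hyperstability theorem [7], fails for trees of linear maximum degree.

Two recent related theorems do not apply here. The Erdős–Sós conjecture was proved in 2026 (see [10]), but our hosts may have average degree close to $2k/3$. Davoodi, Piguet, Řada and Sanhueza-Matamala [2] embed arbitrary trees, but need a dense host with linearly many vertices of degree above $k$.

We prove the asymptotic conjecture for all trees and all hosts.

**Theorem 1.** *For every $\varepsilon>0$ there is $k_0$ such that, for all $k\ge k_0$, every graph $G$ with $\delta(G)\ge(2/3+\varepsilon)k$ and $\Delta(G)\ge(1+\varepsilon)k$ contains every tree on $k$ vertices.*

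Equivalently, the hypotheses of the conjecture force every tree with $(1-o(1))k$ edges. We do not settle the exact conjecture. Section 5 shows that passing to unbounded degrees can change the answer: the second-neighbourhood conjecture of [1], proved asymptotically for bounded-degree trees in [8], is false for general trees.

Section 2 proves a fractional version of Theorem 1 by linear programming duality. Section 3 shows that a counterexample to Theorem 1 is dense near each vertex. Section 4 combines the two using regularity. Cutting a tree into seeds and shrubs is a standard device, as in [4], and our routings are related to the skew-matchings of [2]. The plan of reducing to a dense host follows [7, 8], although we do not use hyperstability.

We omit inessential rounding, and $a\ll b$ means that $a$ is sufficiently small in terms of $b$. A *centroid* of a tree with nonnegative vertex masses is a vertex whose branches each have at most half the total mass.

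**Lemma 2.** *Let $T$ be a rooted tree on $k$ vertices and let $1\le m\le k$. There is a set $S$ containing the root, with $|S|\le4k/m$, such that each component of $T-S$ has at most $m$ vertices and at most one vertex of $S$ directly below it.*

*Proof.* Repeatedly select a lowest vertex whose subtree has more than $m$ vertices, and remove that subtree. Add the root to the selected vertices and close under lowest common ancestors. ∎

A component with no vertex of $S$ below it is *terminal*.

## 2. A fractional embedding theorem

### 2.1 Statement

A *host* is a finite graph $H$ with positive vertex weights and a set $A\subseteq V(H)$. In this section $|X|$ denotes the weight of $X$. The *height* of a vertex is its distance from $A$. We add an auxiliary vertex $x$ with $N(x)=A$, which is not counted in the neighbourhoods of other vertices.

A *guest* is a finite tree whose vertices are called *seeds*. Each seed carries a finite family of rooted trees, called *shrubs*. Each shrub has a nonnegative real multiplicity, which is the *mass* of each of its vertices. We may split a shrub into copies of smaller multiplicity.

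The root of a shrub has depth $1$, and its vertices are *odd* or *even* according to depth. Let $o_s,e_s$ be the odd and even masses at the seed $s$. Colour the seeds properly with classes $0$ and $1$, and let $O_i,E_i$ be the sums of $o_s,e_s$ over class $i$.

A *seating* is a homomorphism from the tree of seeds to $H+x$ sending at most one seed to $x$. A *routing* distributes each shrub of a seed seated at $v$ among walks $v,i,j,l$ with $i,j,l\in V(H)$. The root goes to $i$, the even vertices to $j$, and the other odd vertices to $l$. A *solution* is a seating and a routing in which each vertex of $H$ receives mass at most its weight.

**Theorem 3.** *Let $L\in\mathbb N$. Suppose that $|A|\ge1+1/L$ and that $|N(v)|\ge2/3$ for every $v$ of height at most $25$. Suppose the guest has total mass at most $1$ and $o_s,e_s\le1/3$ for all $s$. Then there is a solution using at most $L+5$ seats, each equal to $x$ or of height at most $20$.*

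Add two adjacent vertices of weight $1$, joined to all vertices of height above $25$. A solution of the required kind does not use them, so we may assume $|N(v)|\ge2/3$ for all $v$. By adding seeds and shrubs, we may assume that the total mass is $1$.

Call $W\subseteq V(H)$ *small* if $|W|<1$, and put
$$P(W)=\{v\in V(H):N(v)\subseteq W\},\qquad R(v,W)=|N(v)\setminus P(W)|.$$
Two vertices are *close* if $|N(u)\cup N(v)|<1$. We use two facts throughout.

**(F1)** If $u,v$ are close, then $|N(v)\setminus N(u)|<1/3$, so $|N(u)\cap N(v)|>|N(v)|/2\ge1/3$. If $W$ is small, any two vertices of $P(W)$ are close.

**(F2)** If $z\notin W$, then $N(z)\cap P(W)=\emptyset$, so $R(v,W)\ge|N(v)\cap N(z)|$.

### 2.2 Duality and two routing rules

Fix a seating and a linear order of $V(H)$. Its initial segments are called *levels*. A routing *satisfies* a level $W$ if it puts mass at most $|W|$ on $W$. The order is *bad* if no routing satisfies all its levels.

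**Lemma 4.** *A seating with no bad order extends to a solution.*

*Proof.* The load vectors of routings form a compact convex set. If there is no solution, separation gives $y\ge0$ with $y\cdot\text{load}>y\cdot\text{weight}$ for every routing. Order the vertices by decreasing $y$. Then $y$ is a nonnegative combination of indicators of levels, so the order is bad. ∎

A level $W$ is *critical* if it is small and $P(W)\ne\emptyset$. Then $|W|\ge2/3$, so $W$ is satisfied if mass $1/3$ avoids it. The largest small level is the *top*.

Call a vertex *safe* if it lies in no small noncritical level. The last neighbour of any vertex, including $x$, is safe. So is every vertex outside some critical level.

In the routings built for a given order, some root mass is *booked*, with at most its weight booked at each vertex. All other mass goes to safe vertices. Such a routing satisfies every noncritical level, so we only check critical levels. In particular, the top of a bad order is critical.

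Unless stated otherwise, $j$ is the last neighbour of $i$, and $l$ is the last neighbour of $j$. A *group* is a family of shrubs with a common seat $v$. There are two basic ways to choose $i$ for a group.

**Odd rule.** Take the last neighbour of $v$. Then the odd mass of the group avoids every level $W$ with $N(v)\not\subseteq W$.

**Even rule.** Route one-vertex shrubs by the odd rule. Book the other roots in $N(v)$, preferring available vertices whose last neighbour is as late as possible. There is room, because the roots of all nontrivial shrubs have mass at most $1/2$.

Under the even rule, for each level $W$, either the group's even mass avoids $W$, or $N(v)\setminus P(W)$ is fully booked. Each booked root outside $P(W)$ has a child outside $W$. Therefore:
$$\text{either the group's even mass avoids }W,\text{ or total mass at least }R(v,W)\text{ avoids }W.\tag{1}$$

### 2.3 Small separators

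**Lemma 5.** *Suppose $V(H)$ is partitioned into $C,Z,D$, with $|Z|\le1/3$ and no edges between $C$ and $D$. If $c\in Z\cup\{x\}$ has neighbours in both $C$ and $D$, there is a solution with at most five seats, all within distance two of $c$.*

*Proof.* Put $c_C=|N(c)\cap C|$ and $c_D=|N(c)\cap D|$. Their sum is at least $1/3$, so assume $c_D\ge1/6$. Let $r$ be a centroid of the guest. Its shrubs have mass $\beta\le2/3$ and root mass at most $1/3$.

Take these shrubs in decreasing order of size until their root mass reaches $c_D$ or none remain. Call this family $\mathcal B_D$ and its mass $\beta_D$. Define $\mathcal B_C,\beta_C$ likewise. Since $\beta_D\ge\beta\min(1,3c_D)$, and similarly for $C$, we have $\beta_C+\beta_D\ge\beta$.

We split the branches at $r$ into two families, of masses $p$ and $q$, with
$$p+\beta_C\ge1/3,\qquad q+\beta_D\ge1/3.\tag{2}$$
If $\beta_D\ge1/3$, take $q=0$. Otherwise all shrubs of $r$ outside $\mathcal B_D$ are single vertices, so $\beta-\beta_D\le1/6$. The permitted interval for $p$ is $[1/3-\beta_C,\,2/3-\beta+\beta_D]$. It has length at least $1/3$ and contains $[1/3,1/2]$. Take one branch of mass at least $1/3$ if there is one, and otherwise add branches until the interval is reached.

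Every vertex of $C$ or $D$ has neighbours of weight at least $1/3$ in its own part. Seat $r$ at $c$, the first family on an edge in $C$, and the second on an edge in $D$.

Consider an order with critical top $U$. Say that a small level $W$ *fills* $C$ if $P(W)$ meets $C$, and similarly for $D$. If $W$ fills $C$, then $|W\setminus D|\ge2/3$ and $|W\cap D|<1/3$. So every vertex of $D$ has a neighbour in $D\setminus W$, and $W$ does not fill $D$.

Suppose $U$ fills a side, which we may call $C$ since (2) is symmetric. Route the shrubs seated in $D$ inside $D\setminus U$. Book the roots of $\mathcal B_D$ in $N(c)\cap D$, and route its other vertices in $D\setminus U$. At most $2/3$ of the mass remains, and these booked roots put at most $|W\cap D|$ on $W$. Hence every level filling $C$ will be satisfied.

Whether or not $U$ fills a side, let $W^*$ be the largest critical level filling neither side. If there is none, finish by the odd rule. Otherwise every seat $v$ has $R(v,W^*)\ge1/3$, and every seat $v\ne c$ has $N(v)\not\subseteq W^*$.

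If the odd mass at seeds other than $r$ is at least $1/3$, finish by the odd rule. If not, the total even mass is at least $1/3$, and we finish by the even rule and (1). Booked one-vertex shrubs do not interfere: they lie in $D$, and exist only if all nontrivial shrubs of $r$ are already routed. In both cases mass $1/3$ avoids $W^*$. Apply Lemma 4. ∎

A *pocket* is a nonempty set $C$ with $|C\cup N(C)|<1$ and $|N(C)\setminus C|<1/3$. Suppose a pocket contains a vertex of height at most $12$. Extend it to a maximal pocket $C$, whose vertices have height at most $14$ by (F1). Put $Z=N(C)\setminus C$.

By maximality, every $c\in Z$ has a neighbour outside $C\cup Z$. If $Z$ is empty, then $A$ meets $C$ and its complement, and we take $c=x$. Either way Lemma 5 proves Theorem 3. It also does so if $A$ meets two components. We therefore assume:
$$A\text{ lies in one component, and no pocket contains a vertex of height at most }12.\tag{3}$$
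From now on all seats in $H$ have height at most $10$. The next subsection applies to every guest of total mass $1$, with no bound on $o_s,e_s$.

### 2.4 Tools

A routed group *earns* $a$ at a critical level $U$ if every critical level $W\subseteq U$ is either satisfied or avoided by mass $a$ of that group. Total earnings of $1/3$ at $U$ satisfy all levels contained in $U$.

**Lemma 6.** *A group seated at $v$ can earn its odd mass at $U$ if $N(v)\not\subseteq U$. It can earn its even mass if $N(v)\subseteq U$ or $R(v,U)\ge1/3$. In particular, it can always earn the smaller of the two.*

*Proof.* The first statement follows from the odd rule. For the second, by (1) it suffices to show $R(v,W)\ge1-|W|$ for all critical $W\subseteq U$. This is clear if $R(v,U)\ge1/3$.

Suppose $N(v)\subseteq U$. If there is $z\in P(W)\setminus W$, then $z$ and $v$ are close, and (F1), (F2) give $R(v,W)\ge1/3$. Otherwise $P(W)\subseteq W$. By (3), $P(W)$ is not a pocket, so $|P(W)|\le|W|-1/3$. Thus $R(v,W)\ge1-|W|$. ∎

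When $O_0\le1/3$ we use one more rule. Let $\mathcal E$ consist of the shrubs of class-$0$ seeds having more even than odd vertices. Let $n$ be its root mass, and put $\sigma=\min(n,1/3-n)$.

**Priority rule.** Consider a group of class-$0$ shrubs seated at $v$, with $N(v)\not\subseteq U$ and $R(v,U)\ge\sigma$. Book the roots of its members of $\mathcal E$ in $N(v)\setminus P(U)$, ahead of all even-rule bookings. Route its other shrubs by the odd rule.

If there is enough room, the group earns its even mass at $U$. If room runs out, then $\sigma<n$, so roots from $\mathcal E$ of mass at least $1/3-n$ are booked outside $P(U)$. These shrubs earn at least twice their root mass. Every other member of $\mathcal E$ can earn at least its root mass, giving $1/3$ in total. So the priority rule has enough room whenever it is impossible to earn $1/3$ at $U$.

A *fork* is a triple $(u,c,v)$ of vertices of $H$ with $u,v\in N(c)$ and $|N(u)\cup N(v)|\ge1$. We allow $u=v$. We seat one class of seeds at the *centre* $c$, and the other, *mobile*, class at $u$ and $v$. There are two settings.

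- **Odd setting.** Class $1$ is mobile and odd mass is called *major*. A small set $W$ *blocks* $z$ if $N(z)\subseteq W$.
- **Even setting** (with $O_0\le1/3$). Class $0$ is mobile and even mass is major. A small set $W$ blocks $z$ if $N(z)\not\subseteq W$ and $R(z,W)<\sigma$.

Mass of the other parity is *minor*. In either setting, at a critical level where $1/3$ cannot be earned, a mobile group can earn its major mass if its seat is not blocked, and its minor mass otherwise.

**Lemma 7 (sliding).** *Let $m$ be the total major mass of the mobile seeds, and $w$ the largest major mass of one of them. Suppose $m\ge1/3\ge w$. Let $t\le1/3$, and suppose*
$$|W\cup W'|\ge4/3-t\quad\text{whenever }W\text{ blocks }u\text{ and }W'\text{ blocks }v.\tag{4}$$
*There is a solution seated on the fork if either*

1. *$m-w\ge t$, or*
2. *the setting is odd, $O_0\le\min(E_0,1/3)$, and $R(c,W)\ge\sigma$ for all small $W$.*

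In the odd setting, (4) always holds with $t=1/3$. It also holds if $|N(u)\cap N(v)|\le t$.

*Proof.* Start with all mobile seeds at $u$, and move them to $v$ one at a time. Suppose each of these seatings has a bad order, and fix one for each. By (4), its top blocks at most one of $u,v$. Since $m\ge1/3$, it blocks exactly one: $u$ for the first seating, and $v$ for the last.

Take consecutive seatings whose tops block $u$ and $v$ respectively. Let $s$ be the seed moved between them. Let $p,q$ be the major masses at $u,v$ of the other mobile seeds, so $p+q\ge m-w$.

In the first seating, let the group at $v$ earn $q$ at the top. This satisfies all levels of weight at least $1-q$. Hence the largest level $W$ with $|W|<1-q$ is critical, and we cannot complete the routing to earn $1/3$ at $W$. Thus $W$ blocks $u$, and
$$q+(\text{minor mass at }u,\text{ including }s)+g(W)<1/3,$$
where $g(W)$ is the larger amount that our rules let the group at $c$ earn. The second seating similarly gives a set $W'$ blocking $v$, with $|W'|<1-p$ and the corresponding inequality.

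Add the two inequalities. Since the total mass is $1$ and $w\le1/3$, the sum $g(W)+g(W')$ is less than the mass at $c$. So this group fails, at both levels, to earn the larger of its odd and even masses. Under (2) of the statement, this contradicts Lemma 6 and the priority rule.

In general, Lemma 6 gives either $N(c)\subseteq W\cap W'$ or $R(c,W),R(c,W')<1/3$. In the latter case $P(W)$ meets $P(W')$. Either way $|W\cap W'|\ge2/3$. Therefore
$$2-p-q>|W|+|W'|\ge2-t,$$
which gives $m-w<t$. ∎

Call an edge *wide* if its ends are not close.

**Lemma 8.**

**(a)** *Suppose $U_1$ is small, $|P(U_1)|\ge2/3$, and $P(U_1)$ contains a vertex of height $h\le7$. Then there is a wide edge $zb$, with $z$ of height at most $h+2$, such that $|(N(z)\cup N(b))\setminus P(U)|\ge1/3$ for all small $U$.*

**(b)** *If no fork has a centre of height at most $3$, then any two vertices of the component of $A$ joined by an even walk are close.*

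**(c)** *If $(u,c,v)$ is a fork and $R(c,W)<t\le1/3$ for some small $W$, there is a fork $(c,c',z)$ with $c'\in\{u,v\}$ and $|N(c)\cap N(z)|<t$.*

*Proof.* (a) Put $P_1=P(U_1)$. It is not a pocket, so there is $z\in P_1\setminus U_1$. By (F2), $N(z)$ is disjoint from $P_1$. By (F1), every vertex of $P_1$ sees more than half of $N(z)$. So some $b\in N(z)$ has $|N(b)\cap P_1|\ge1/3$, and $zb$ is wide.

Suppose the last assertion fails for $U$. Then every vertex of $P_1$ has a neighbour in $N(z)\cap P(U)$, so $P_1\subseteq U$. Also some $p\in N(b)\cap P_1$ lies in $P(U)$. Hence $|U|\ge|P_1|+|N(p)\cap N(z)|>1$, a contradiction.

(b) By (F1), two vertices close to the same vertex have a common neighbour. So any walk of length four starting in $A$ can be shortened to length two. All heights in the component are therefore at most $3$, and it contains no fork. The same shortening now applies to every even walk.

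(c) Take $z\in(N(u)\cup N(v))\setminus W$ and use (F2). ∎

**Lemma 9.** *Suppose $a\in A$ is close to every vertex of $A$, all shrubs are single vertices, and $O_0\le2/3$. Then there is a solution with at most $L+3$ seats, with class $0$ at $a$ and class $1$ in $N(a)\cup\{x\}$.*

*Proof.* Route the mass of class $0$ into $N(a)$. Seat a heaviest class-$1$ seed, of mass $w$, at $x$. Partition the other class-$1$ seeds into at most $L+1$ bundles, each of mass at most $w+1/L$, and treat these in turn.

When a bundle of mass $\mu$ is treated, the unused weight in $A$ is at least $1/L+w+\mu\ge2\mu$. By (F1) and averaging, some $b\in N(a)$ sees half of this weight. Seat the bundle at $b$ and route it there. Route the mass at $x$ last. ∎

### 2.5 Proof of Theorem 3

**Case 1: no wide edge has an end of height at most $5$.**

Let $v=x$, or let $v$ have height at most $5$. A group at $v$ can always earn its even mass. Indeed, if $v\ne x$ has a neighbour $z\notin U$, then $R(v,U)\ge1/3$ by (F1) and (F2). For $v=x$, the same bound follows from Lemma 8(a).

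Apply Lemma 4 to one seed at $v$ carrying a star with $y\ge1$ leaves. The argument does not require $y$ to be an integer. We obtain a random walk $v,i,j$ with
$$\Pr(i=z)+y\Pr(j=z)\le(1+y)|\{z\}|\quad\text{for all }z.\tag{5}$$

Call a routing of mass $\mu$ *proportional* if it loads each vertex by at most $\mu$ times its weight. Consider a shrub with $o$ odd and $e$ even vertices. If $e\ge o$, then (5) with $y=e/o$ and $l=i$ routes it proportionally. If $o>e>0$, then (5) with $y=(o-1)/e$ routes its non-root vertices proportionally, from any root position of height at most $5$.

It remains to choose seats of height at most $4$ (or $x$) and route the roots of the shrubs with $o>e$ proportionally. After rescaling, we may therefore assume that all shrubs are single vertices. Name the classes so that $O_1\ge1/2$, and let $w$ be the largest mass of a class-$1$ seed.

If any seed has mass at least $1/3$, seat it at $x$ and the others on an edge meeting $A$. This seed always earns $1/3$. So assume there is no such seed.

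By Lemma 9, we may assume that some $a,a'\in A$ are not close. Every edge meeting $A$ lies in a triangle, so $a,a'$ are joined by an even walk. Lemma 8(b) gives a fork with centre of height at most $3$. Lemma 7 now applies unless $O_1-w<1/3$, in which case $w>1/6$.

If some edge meeting $A$ has neighbourhood union of weight at least $5/6$, seat the seed of mass $w$ at $x$ and the others on this edge. Each end carries mass at most $1/2$, and together they carry less than $5/6$. Hall's condition holds, so there is a solution.

Otherwise choose $b\in N(a)$ and $b'\in N(a')$. A common neighbour of $a,a'$ would give $|N(a)\cup N(a')|<5/6+1/6$. So $N(a)$ and $N(a')$ are disjoint. Moreover, $N(a)\cap N(b)$ and $N(a')\cap N(b')$ both have weight above $1/2$. Thus neither of $a,b$ is close to either of $a',b'$.

Seat a centroid at $x$. Split its branches into two families of mass at most $2/3$, and seat these on $ab$ and $a'b'$. Again Hall's condition holds.

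**Case 2: some wide edge has an end of height at most $5$, and $O_1+E_0,\ O_0+E_1\ge1/3$.**

There is a wide edge $uv$ such that $X=(N(u)\cup N(v))\setminus P(U)$ has weight at least $1/3$ for every small $U$. Either the given edge has this property, or Lemma 8(a) supplies one that does. Seat class $0$ at $u$ and class $1$ at $v$, and consider a critical top $U$.

If $U$ contains one of $N(u),N(v)$, it does not contain the other. One class earns its even mass and the other its odd mass, which suffices.

Otherwise both classes can earn their odd mass. Partition $X$ into $X_u\subseteq N(u)$ and $X_v\subseteq N(v)$. If either part can hold all roots of nontrivial shrubs at its seat, that class earns its even mass and we finish as before. If neither can, we book all of $X$ with such roots, and mass $1/3$ avoids $U$.

**Case 3: neither case above applies.**

Name the classes so that $O_1+E_0>2/3$ and $O_0+E_1<1/3$.

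**Case 3a: no fork has a centre of height at most $3$.** The component of $A$ has a wide edge, so it is bipartite by Lemma 8(b). Let its sides be $K,K'$, with $|A\cap K|\ge1/2$.

Suppose $A\subseteq K$, and fix $a\in A$. Apply Lemma 9 to the odd masses of class $1$ alone, rescaled. This seats the guest and routes these masses proportionally into $K$, with $l=i$. For these shrubs, choose $j$ from $N(i)$ in proportion to weight. For class-$0$ shrubs, choose $j$ from $A$ and then $i=l$ from $N(a)\cap N(j)$, also in proportion to weight. The load per unit weight is at most $O_1+E_0\le1$ on $K$, and at most $\frac32E_1+3O_0\le1$ on $K'$.

Suppose instead that $A$ meets both sides. Give a seed the value $o_s-e_s$ in class $1$ and $e_s-o_s$ in class $0$. The values have sum $D\in(1/3,1]$. Orient each edge of the guest towards a side of value at least $D/2$, and let $r$ be a sink. Every branch at $r$ has value at most $D/2$, and together they have value at least $D-1/3$.

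Some set of branches has value in $[D/2-1/6,D/2+1/6]$. To find it, take a single branch if one reaches this interval, and otherwise add branches one at a time. Seat $r$ at $x$. Start the chosen branches on an edge from $A\cap K'$ and the others on an edge from $A\cap K$. Route the roots of the shrubs of $r$ into $A\cap K$. Each side of $H$ is now due mass at most $2/3$, so the rest can be routed greedily.

**Case 3b: there is a fork $(u,c,v)$ with centre of height at most $3$.** Seating a class-$1$ seed $s$ at $x$, and the rest on an edge, earns $o_s+\min(O_0,E_0)$. So we may assume
$$o_s<1/3-\min(O_0,E_0)\quad\text{for all class-1 seeds }s.\tag{6}$$

If $O_0\ge E_0$, then (6) gives $O_1-o_s>1/3$. Apply Lemma 7 in the odd setting with $t=1/3$.

If $E_0>O_0$ and $O_1\ge1/3$, then (6) gives $O_1-o_s>O_0\ge\sigma$. Either Lemma 7(2) applies, or Lemma 8(c) gives a fork to which Lemma 7(1) applies in the odd setting with $t=\sigma$.

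Finally suppose $O_1<1/3$, so $E_0>1/3>O_0$. Put
$$g=1/3-O_0-\min(O_1,E_1).$$
If $g\le0$, any edge meeting $A$ works by Lemma 6. Assume $g>0$. Since $\max(O_1,E_1)<1/3$, we have $E_0>1/3+g$, and so $E_0-O_0\ge2g$. Put $\tau=\min(g,n/2)$.

Suppose some $a$ of height at most $6$ has $R(a,U)\ge\tau$ for every small $U$. Seat class $0$ at $a$ and class $1$ at a neighbour. If the top $U$ contains $N(a)$, we earn $E_0$. Otherwise book root mass $\tau$ from $\mathcal E$ outside $P(U)$, choosing shrubs with the largest excess of even over odd vertices. Route the other class-$0$ shrubs by the odd rule. The chosen excess is at least $\tau$, and is at least $(E_0-O_0)/2$ if $\tau=n/2$. So class $0$ earns $O_0+g$, and class $1$ earns the remaining $\min(O_1,E_1)$.

We may therefore assume that each such $a$ has a small set $U_a$ with $R(a,U_a)<\tau$. By Lemma 8(c), we may replace the fork by one with $|N(u)\cap N(v)|<\tau$. We verify (4) in the even setting, with $t=\tau$.

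Let $W$ block $u$ and $W'$ block $v$. Put $X=N(u)\cap P(U_u)$. Since $\tau+\sigma<2/3$, there is $a\in X\cap P(W)$. The set
$$X\cup\bigl(N(v)\cap P(W')\bigr)$$
has weight at least $4/3-2\tau-\sigma\ge1$, so it contains some $z\notin U_a$. By (F2), $|N(a)\cap N(z)|<\tau$. By (F1), $z\notin X$, so $z\in P(W')$. Hence $|W\cup W'|\ge|N(a)\cup N(z)|\ge4/3-\tau$.

Since $E_0-e_s\ge g\ge\tau$ for every seed $s$, Lemma 7 applies. This proves Theorem 3. ∎

## 3. The structure of a counterexample

From now on $|X|$ denotes cardinality. Fix $0<\varepsilon<1/100$, let $k$ be large, and suppose $G,T$ are a counterexample to Theorem 1. Let $x$ have degree at least $(1+\varepsilon)k$. All constants are independent of $k,G,T$. Put
$$d=(2/3+\varepsilon)k,\qquad\theta=(1/3+\varepsilon/4)k.$$

The *$t$-core* of a graph is what remains after repeatedly deleting vertices of degree below $t$. Suppose a graph has minimum degree at least $d'$, we remove a set $Z$, and a further set $P$ is deleted in forming the $t$-core. Summing degrees over $P$ gives
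$$e(P,Z)\ge(d'-2t)|P|.\tag{7}$$
Let $\operatorname{cl}(Z)$ be the set of vertices of $G$ outside the $\theta$-core of $G-Z$.

**Lemma 10.** *There is $C_0$ such that $|\operatorname{cl}(\Pi)|\le C_0\max(|\Pi|,k)$ for all $\Pi\subseteq V(G)$.*

*Proof.* We may assume $|\Pi|\ge k$. Suppose $P=\operatorname{cl}(\Pi)\setminus\Pi$ has size $N\ge(C_0-1)|\Pi|$. We will embed a third of $T$ so thinly that the rest follows greedily.

*Finding a structure.* Each vertex of $P$ has at least $d-\theta$ neighbours in $P\cup\Pi$. By (7), $e(P,\Pi)\ge\varepsilon kN/2$. As $G$ is $T$-free, each set $X$ spans at most $k|X|$ edges. So the vertices of $P$ with more than $2k$ neighbours in $\Pi$ send at most $2k|\Pi|$ edges there. It follows that at least $\varepsilon N/10$ vertices of $P$ have at least $\varepsilon k/4$ neighbours in $\Pi$. Also, the degrees in $P$ sum to at most $3kN$.

Take $1/C_0\ll1/C_2\ll1/C_1\ll\eta\ll\varepsilon$. By choosing among $3/\eta$ disjoint intervals, we may assume that the vertices of $P$ with degree in $(C_1k,C_2k]$ have degree sum at most $\eta kN$. Let $W$ consist of the vertices of $P$ of degree at most $C_1k$. Let $\Pi^+$ consist of $\Pi$ and the vertices of $P$ of degree above $C_2k$, so $|\Pi^+|\le4N/C_2$.

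At least $\varepsilon N/20$ vertices of $W$ have at least $\varepsilon k/4$ neighbours in $\Pi^+$ and at least $(1/3+\varepsilon/2)k$ in $\Pi^+\cup W$. Choose a set $Y$ of at least half of them such that either

- (i) each vertex of $Y$ has at least $\theta$ neighbours in $\Pi^+$, or
- (ii) each vertex of $Y$ has at least $\varepsilon k/4$ neighbours in $W$.

Treat $Y$ and $W$ as separate copies. Repeatedly delete vertices of $\Pi^+$ with fewer than $\sqrt{C_2}\,k$ neighbours in $Y$, vertices of $W$ with fewer than $\eta k$ neighbours in $Y$, and vertices of $Y$ that have lost $\varepsilon k/8$ neighbours. At most $8(4/\sqrt{C_2}+\eta)N/\varepsilon<|Y|$ vertices leave $Y$. Keep the same names for the remaining sets.

Let $\psi\in\Pi^+$ and $|Z|\le21k/\varepsilon$. Then $\psi$ has a neighbour in $Y\setminus Z$. In case (ii), the bipartite graph between $Y$ and $W$ has degrees between $\eta k$ and $C_1k$. By (7), after removing $Z$, its $\eta k/3$-core still contains a neighbour of $\psi$. So any rooted tree on at most $\sqrt k$ vertices can be embedded alternately in $Y,W$, avoiding $Z$, with its root in $Y\cap N(\psi)$.

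*Choosing a subtree.* In case (i), let $T'$ be a subtree with $2k/3$ vertices, and $S'$ its smaller colour class.

In case (ii), apply Lemma 2 with $m=\sqrt k/2$. Name the colour classes of $T$ so that the terminal components with parent in class $0$ have at most $k/2$ vertices in total. Delete them to obtain $T'$. Let $S'$ consist of the class-$1$ vertices of $S$ and the children in $T'$ of its class-$0$ vertices. Then $|S'|=O(\sqrt k)$.

In both cases $S'$ lies in one colour class. The components of $T'-S'$, called *pieces*, have at most $\sqrt k$ vertices each and at least $k/3$ in total. We can embed $T'$ outwards from a vertex of $S'$, with $S'$ in $\Pi^+$, so that each new piece avoids any prescribed set of size $21k/\varepsilon$.

*Spreading the pieces.* For a vertex $p$ of degree below $k$, let $n_p$ count its neighbours among the images of pieces so far. Put $\omega(p)=2^{n_p/\sqrt k}$ if $n_p>0$. In all other cases put $\omega(p)=0$. Let $\Phi=\sum_p\omega(p)$.

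At most $20k/\varepsilon$ vertices $z$ have $\omega(N(z))>\varepsilon\Phi/20$. Let the next piece avoid these and all used vertices. A piece with $t$ vertices then increases $\Phi$ by at most $\varepsilon t\Phi/(20\sqrt k)+2C_1kt$. At the end,
$$\Phi\le2C_1k^2e^{\varepsilon\sqrt k/20},$$
so every $n_p\le\varepsilon k$. At most $2k/3$ vertices of $T$ lie outside the pieces. Hence the embedding extends greedily to $T$, a contradiction. ∎

We next describe another way to finish an embedding. Root $T$ at a centroid $r$, and take $S$ from Lemma 2 with $m=\varepsilon k/20$. Split the branches at $r$ into two families, each with at least $k/3-1$ vertices.

In each family, grow from $r$ a subtree $T_i$ with $(1/3\pm\varepsilon/20)k$ vertices. At each step add a vertex of $S$, or a component of $T-S$ with the vertex of $S$ directly below it, if any. Call $T_1,T_2$ the *thirds*. Their *boundary vertices*, those with a neighbour outside $T_1\cup T_2$, lie in $S$.

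Suppose $T_1\cup T_2$ is embedded, with the thirds having images $U_1,U_2$. Call a vertex *choked* if it has fewer than $\theta$ neighbours outside $U_1\cup U_2$. A choked vertex has degree below $2k$ and at least $\varepsilon k/2$ neighbours in each $U_i$.

**Finishing rule.** If at most $\varepsilon k/50$ vertices are choked, and no boundary vertex has a choked image, then the embedding extends greedily through unchoked vertices. Each step has at least $\varepsilon k/10$ choices.

**Lemma 11.** *There is $C$ such that $\Delta(G)\le Ck$.*

*Proof.* Let $1/C\ll1/M\ll\varepsilon,1/C_0$, and suppose $\deg v>Ck$. By Lemma 10, we can successively embed $M$ copies of each third, with $r$ at $v$ and otherwise disjoint. Each copy uses the $\theta$-core left after removing all used vertices.

A vertex choked for one of the $M^2$ pairs lies in the closure of the union of all copies. This closure has size at most $C_0Mk$. Since a choked vertex has degree below $2k$, it is choked for at most $25/\varepsilon^2$ pairs. There are at most $2M|S|$ boundary images.

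For a random pair, the expected number of choked vertices is thus $O(k/M)$, and that of choked boundary images is $O(1/M)$. The finishing rule applies to some pair, a contradiction. ∎

By Lemma 11, Chernoff's bound and the local lemma, we can partition $V(G)$ into boundedly many parts that split every neighbourhood in prescribed proportions, up to $o(k)$. We can also split polynomially many additional sets of size $O(k)$ in this way.

**Lemma 12.** *There is $\gamma>0$ such that, for each $r\in V(T)$, the components of $T-r$ of order at most $\gamma k$ contain fewer than $k/3$ vertices at odd distance from $r$, and fewer than $k/3$ at even distance.*

*Proof.* Take $\gamma\ll\xi\ll\zeta\ll1/m\ll\varepsilon,1/C$, and suppose the statement fails at $r$. Call odd vertices *major* if the odd bound fails, and otherwise call even vertices major. Choose a family $\mathcal F$ of these components with between $k/3$ and $k/3+\gamma k$ major vertices.

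Fix $A\subseteq N(x)$ of size $(1+\varepsilon)k$. Let $Q$ be the set of vertices with at least $\xi k$ neighbours in $A$, so $|Q|\le k/\xi^2$. For $a\in A$, put
$$B(a)=\{z\in A\setminus N(a):|N(a)\cap N(z)|\ge\theta\}.$$
Partition $V(G)$ into $V_0,\dots,V_m$, evenly splitting all neighbourhoods, $A$, and all sets $B(a)$, $N(a)\setminus Q$ and $N(a)\cap N(z)$ with $a\in A$. Write $V_{<i}=V_0\cup\dots\cup V_{i-1}$ and $\kappa=k/m$.

Split $\mathcal F$ into $m$ batches with equal numbers of odd vertices and equal numbers of even vertices, up to $\zeta k$. A random split works by Chebyshev's inequality. Split the rest of $T-r$, in top-down order, into $m$ equal batches.

In round $i=1,\dots,m$ we embed the $i$th batch of $\mathcal F$, and then the $i$th other batch. Major vertices of $\mathcal F$ go into $V_{<i}$, and all other vertices into $V_{<i}\cup V_i$. Up to errors $O(m\zeta k)$, during round $i$ at most $i\kappa$ vertices are used, and at most $2\kappa/3$ of these lie in $V_i$.

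Thus $A\cap V_{<i}$ always has at least $\varepsilon\kappa/2$ free vertices, and every vertex has at least $\varepsilon\kappa/2$ free neighbours in $V_i$. The second batch can therefore be embedded greedily. It remains to embed a component $F\in\mathcal F$ during round $i$. We use two observations.

**(a)** Let $J$ be the graph on the free vertices of $V_{<i}$. Call a vertex of $G$ *shut* if it has fewer than $\zeta k$ neighbours in $J$. By (7) in $G[V_{<i}]$, at most $3Cmk$ vertices of $J$ lie outside its $\gamma k$-core. These meet at most $3Cm\gamma k^2$ edges of $J$, so all but $\zeta k/4$ of them are shut.

**(b)** If at least $\zeta k/2$ vertices each have at least $\zeta k$ neighbours in a disjoint set of size at most $k/\xi^2$, the bipartite graph between them has a nonempty $\gamma k$-core.

*Odd vertices are major.* Put $r$ at $x$. If the $\gamma k$-core of $J$ meets $A$, embed $F$ there. Otherwise $A\cap V(J)$ has at least $\varepsilon\kappa/3$ shut vertices.

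At most $\xi k^2$ edges join $A$ to used vertices outside $Q$. So all but $\xi k/\zeta$ of these shut vertices have fewer than $2\zeta k$ neighbours in $V_{<i}\setminus Q$, and hence fewer than $3\zeta k$ in $V_i\setminus Q$. Apply (b) to them and the free part of $V_i\cap Q$. This embeds $F$ with its odd vertices in $A\cap V(J)$.

*Even vertices are major.* Now $\mathcal F$ has $y<k/3$ odd vertices. During the first batch of the round, at most $y/m+O(\zeta k)$ vertices of $V_i$ are used. Consequently,
$$a\in A,\ |N(a)\cap N(z)|\ge\theta\ \Longrightarrow\ a,z\text{ have at least }2\zeta k\text{ common free neighbours in }V_i.\tag{8}$$

Suppose some $a\in A$ has $|B(a)|\ge(1+\varepsilon/2)k-y$. Put $r$ at $a$, and keep all odd vertices of $\mathcal F$ in $N(a)$, which is disjoint from $B(a)$. Then $B(a)\cap V_{<i}$ always has at least $\varepsilon\kappa/4$ free vertices. By (8) and (b), we can embed $F$ between these and $N(a)\cap V_i$.

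Otherwise $|A\setminus B(a)|\ge y+\varepsilon k/2$ for all $a\in A$. Put $r$ at $x$. As before, we may assume that the set $Z$ of shut vertices in $A\cap V(J)$ has size at least $\varepsilon\kappa/3$.

Any two shut vertices have at least $(1/3+\varepsilon)i\kappa$ common neighbours among the used vertices of $V_{<i}$. If one of them lies in $A$, they therefore have at least $\theta$ common neighbours in $G$.

For each $z\in Z$, the set $(A\setminus B(z))\cap V_i$ has at least $\varepsilon\kappa/4$ free vertices. Those that are shut must be adjacent to $z$. If all free vertices of $A\cap V_i$ were shut, they would send at least $\varepsilon^2\kappa^2/12>\zeta k|A|$ edges to $Z$, which is impossible. So we can put the root of $F$ at a free vertex $p\in A\cap V_i$ that is not shut.

If $p$ has $\gamma k$ neighbours in the core of $J$, finish $F$ there. Otherwise, by (a), it has at least $\zeta k/2$ shut neighbours in $J$. Fix $z\in Z$, and apply (8) and (b) to these neighbours and the free part of $N(z)\cap V_i$. This finishes $F$ with its even vertices in $N(p)\cap V_{<i}$.

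In every case $T$ embeds, a contradiction. ∎

**Lemma 13.** *For every $\eta>0$ there is $M$ such that, for large $k$, every vertex $v$ has a set $Q$ with $|Q|\le Mk$ and $e(N(v),V(G)\setminus Q)\le\eta k^2$.*

*Proof.* Let $r$ be a centroid of $T$. By Lemma 12, the family of branches for $T_2$ can be chosen from those of order above $\gamma k$. Also $r$ has at most $k/3+1/\gamma$ children.

This time, start growing each third from $r$ and all its children in the relevant family. Let $S^+$ consist of $S$ and the at most $1/\gamma$ children of $r$ in $T_2$. Then $r$ is not a boundary vertex. Every boundary vertex outside $S^+$ is a child of $r$ and a leaf of $T_1$.

Take $\xi\ll1/h\ll\eta,\gamma,\varepsilon,1/C,1/C_0$. Define
$$Q_0=N(v)\cup\{v\},\qquad Q_{i+1}=\operatorname{cl}\bigl(Q_i\cup\{w:|N(w)\cap Q_i|\ge\xi k\}\bigr).$$
By Lemmas 10 and 11, $Q=Q_{h^2}$ has size $O(k)$. Suppose it fails the statement. Then at least $\eta k/(2C)$ vertices of $N(v)$ each have at least $\eta k/(2C)$ neighbours outside $Q$.

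By averaging, there is $i\le h^2-h$ for which at least $1/\gamma$ of these vertices each have at most $\varepsilon k/8$ neighbours in $Q_{i+h}\setminus Q_i$. Call them *selected*. Call the vertices of $Q_i$ *inner*, and those outside $Q_{i+h}$ *outer*. The outer vertices induce minimum degree at least $\theta$.

Suppose a selected vertex $u$ has at least $\varepsilon k/8$ inner neighbours. Put $r$ at $u$. On one side, inner or outer, $u$ has at least $(1/3+7\varepsilon/16)k$ neighbours. Assign $T_1$ to that side and $T_2$ to the other. Embed the outer third greedily, using outer vertices apart from $u$.

Otherwise every selected vertex has at most $\varepsilon k/4$ non-outer neighbours. Put $r$ at $v$, its children in $T_2$ at selected vertices, and the rest of $T_2$ at outer vertices. Here $T_1$ is the inner third.

In either case, let $U$ be the image so far. Define:

- $Z_1$: the vertices with at least $\varepsilon k/2$ neighbours in $U$;
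- $Z_2$: the vertices with at least $\varepsilon^2k/200$ neighbours in $Z_1$;
- $Z_3$: the neighbours outside $Q_{i+h-1}$ of the embedded vertices of $S^+$.

Put $Z=U\cup Z_1\cup Z_2\cup Z_3$. Then $|\operatorname{cl}(Z)|=O(k)$, with a constant independent of $h,\xi$.

We claim that $\operatorname{cl}(Z)\cap Q_i$ is *negligible*, meaning that its size divided by $k$ can be made arbitrarily small by the choice of $h,\xi$. For any $X$,
$$e(X,Q_j)\le Ck|X\cap Q_{j+1}|+\xi k|X|.\tag{9}$$
Applying this to $U$ and then to $Z_1$ shows that $Z\cap Q_{i+h-2}$ is negligible. Choose $j\in[i,i+h-3]$ such that $\operatorname{cl}(Z)$ has $O(k/h)$ vertices in $Q_{j+1}\setminus Q_j$. Put
$$P=(\operatorname{cl}(Z)\setminus Z)\cap Q_j,\qquad X=\operatorname{cl}(Z)\setminus P.$$
Then $X\cap Q_{j+1}$ is negligible. Each vertex of $P$ has at least $d-\theta$ neighbours in $Z$ or deleted before it, while $P$ spans at most $\theta|P|$ edges. So $e(X,P)\ge\varepsilon k|P|/2$, and (9) proves the claim.

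We can therefore embed the inner third, apart from $r$, outside $\operatorname{cl}(Z)$. All choked vertices lie in $Z_1$, so no newly used vertex is choked. Since we avoided $Z_2$, at most $\varepsilon k/50$ vertices are choked. Each previously embedded vertex of $S^+\setminus\{r\}$ has at most $\varepsilon k/4$ neighbours in $Q_{i+h-1}$. Since we avoided $Z_3$, it is not choked.

The finishing rule now applies, unless $T_1$ is outer and some of its leaves adjacent to $r$ have choked images. In that case the image of $r$ still has at least $\varepsilon k/4$ unused outer neighbours, because $r\in S^+$. Move these at most $\varepsilon k/50$ leaves to unchoked neighbours. The slack in the finishing rule then lets us complete $T$, a contradiction. ∎

## 4. Proof of Theorem 1

We continue with the counterexample of Section 3.

### The host

Set aside a reservoir $V^*$ containing between an $\varepsilon/30$ and an $\varepsilon/10$ fraction of every neighbourhood.

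Let $\eta\ll\varepsilon$. There are sets $N(x)=Q_0\subseteq\dots\subseteq Q_{26}$, each a union of boundedly many neighbourhoods, with
$$e(Q_i,V(G)\setminus Q_{i+1})\le\eta k^2.$$
Indeed, given $Q_i$, Lemma 13 gives a set $Q'$ of size $O(k)$ with $e(Q_i,V(G)\setminus Q')\le\eta k^2/2$. Starting from $Q_i$, add neighbourhoods as long as one covers $\eta k^2/(2|Q_i|)$ new vertices of $Q'$. This takes boundedly many steps and gives $Q_{i+1}$.

Delete all edges from $Q_i$ to $V(G)\setminus Q_{i+1}$, for $i\le25$. Delete the at most $\varepsilon k/8$ vertices that lose more than $\varepsilon k/8$ edges. Also delete $x$, $V^*$ and everything outside $Q_{26}$. At most $Mk$ vertices remain, for a constant $M$. The remaining vertices of $Q_{25}$ have degree at least $(2/3+0.6\varepsilon)k$, and at least $(1+0.6\varepsilon)k$ vertices of $Q_0$ remain.

Take $\rho\ll\zeta\ll\alpha\ll\varepsilon,1/M$. Apply the degree form of the regularity lemma [6], refining the partition given by the $Q_i$. It gives boundedly many independent clusters $V_1,\dots,V_t$ of equal size $n$, after deleting at most $\rho Mk$ vertices and at most $(\alpha+\rho)Mk$ further edges at each vertex. Each pair of clusters is $\rho$-regular, with density $0$ or at least $\alpha$. Until the final step, neighbourhoods refer to this graph, with $x$ joined to the clusters in $Q_0$.

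Form a random graph $H$ with $N$ vertices for each cluster, joining vertices independently according to the densities. Give each vertex weight $n/((1+\varepsilon/4)kN)$. Let $A$ consist of the vertices representing clusters in $Q_0$. For large $N$, we can fix $H$ with two properties.

- It satisfies the host conditions of Theorem 3, with $L=\lceil5/\varepsilon\rceil$.
- Any at most $1/\zeta$ vertices, whose clusters have densities $d_1,d_2,\dots$ to $V_j$, together see at most a fraction $1-\prod_i(1-d_i)+\zeta$ of the vertices representing $V_j$.

The second property remains true when vertices are repeated.

### The guest

Take $\beta\ll\gamma,\rho,1/t$, and apply Lemma 2 with $m=\beta k$. For each nonterminal component, let $p_1,\dots,p_\ell$ be its downward path between its two neighbours in $S$.

If $\ell\le10/\beta$, add the whole path to $S$. Otherwise choose $p_{b-1},p_b$ among the last $4/\beta$ vertices, with $b$ odd, so that they and the subtrees hanging from them off the path form at most a $\beta$ fraction of the component. Call this part the *tail*. Add $p_1,p_{b+1},\dots,p_\ell$ to $S$. The new component containing $p_2,\dots,p_b$ is a *link*, and the link minus its tail is its *body*.

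Now $|S|$ is bounded, and every component of $T-S$ is terminal or a link. Each vertex of $S$ has at most one link directly below it. The tails have at most $\beta k$ vertices in total.

The guest has seed set $S$, with the edges of $T[S]$ and one edge for each link. The shrubs of a seed are the terminal components and the body directly below it. Give each multiplicity $1/((1+\varepsilon/8)k)$. By Lemma 12, Theorem 3 applies.

Take the resulting solution, and choose a walk for each shrub independently according to its routing. This assigns clusters to its vertices. Let $a_{sj}$ count the terminal shrubs of $s$ with root assigned to $V_j$, and let $b_{sj}$ be their total order. Let $d_{sj}$ be the density from the cluster of $s$ to $V_j$. For a seed at $x$, this is $1$ or $0$. Note that $a_{sj}>0$ implies $d_{sj}\ge\alpha$.

Each vertex of $H$ receives at most $(1-\varepsilon/10)n/N$ tree vertices in expectation. By Chebyshev's inequality, we can fix the walks so that each cluster receives at most $(1-\varepsilon/10+\zeta)n$ vertices, and each $a_{sj}$ is within $o(k)$ of its mean. Thus for every set $S'$ of at most $1/\zeta$ seeds,
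$$\sum_{s\in S'}a_{sj}\le(1-\varepsilon/10)\Bigl(1-\prod_{s\in S'}(1-d_{sj})+2\zeta\Bigr)n.\tag{10}$$

Assign the odd vertices of a tail to the cluster of its link's root. Assign its even vertices to the cluster of the seed above the link. Since $p_b$ is even, this is compatible with the seed below.

There is one possible exception: a link whose upper seed is at $x$. Assign that whole link alternately to the cluster of its lower seed, which lies in $Q_0$, and to an adjacent cluster.

### Embedding the seeds

Split each $V_j$ into a *buffer* of size $\varepsilon n/30$ and a remainder $V'_j$. Map the seed seated at $x$, if any, to $x$. Embed the other seeds top-down. Choose each uniformly among the unused vertices of its buffer that satisfy two conditions.

- It is adjacent to the image of its parent in $T$, if that parent is a seed.
- It sees at least an $\alpha/2$ fraction of the buffer of each cluster assigned to one of its neighbours in $S$ or in a link.

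The second condition involves at most $L+7$ buffers, so there are at least $\alpha\varepsilon n/100$ choices. Write $N(s)$ for the neighbourhood of the image of $s$. By regularity, for any $Y\subseteq V_j$ determined by earlier choices,
$$\Pr\Bigl(\bigl||N(s)\cap Y|-d_{sj}|Y|\bigr|>\rho n\Bigr)\le\sqrt\rho.\tag{11}$$

Put $b_j=\sum_sb_{sj}$. A seed with $b_{sj}>0$ is *heavy* for $j$ if $b_{sj}\ge\zeta b_j$, and *light* otherwise. Call $j$ *good* if the following hold.

**(G1)** Every set $S'$ of heavy seeds sees at least a fraction $1-\prod_{s\in S'}(1-d_{sj})-\zeta$ of $V'_j$.

**(G2)** For every $Y\subseteq V_j$ with $|Y|\ge\varepsilon n/30$, the light seeds with fewer than $\alpha|Y|/2$ neighbours in $Y$ satisfy $\sum b_{sj}\le\zeta^{1/5}b_j$.

Applying (11) successively to the uncovered part of $V'_j$ shows that (G1) fails with probability at most $2^{1/\zeta}\zeta^{-1}\sqrt\rho$.

For (G2), define $f_s=\mathbf 1_{N(s)}-d_{sj}$ on $V_j$. By (11), $\mathbb E|\langle f_s,f_{s'}\rangle|\le4\sqrt\rho\,n$ for $s\ne s'$. Hence
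$$\mathbb E\sum_{s,s'\text{ light}}b_{sj}b_{s'j}|\langle f_s,f_{s'}\rangle|\le2\zeta b_j^2n.$$
With probability at least $1-2\sqrt\zeta$, the sum is at most $\sqrt\zeta\,b_j^2n$. If the deficient seeds in (G2) have $\sum b_{sj}=b$, then $\sum b_{sj}f_s$, taken over these seeds, has average at most $-\alpha b/2$ on $Y$. Cauchy–Schwarz gives $\alpha^2b^2|Y|/4\le\sqrt\zeta\,b_j^2n$, which implies (G2).

We can therefore fix the seeds so that the indices that are not good satisfy $\sum b_j\le3\sqrt\zeta\,k$.

### Embedding the components

For each good $j$, Hall's theorem, (10) and (G1) give disjoint *private sets* in $N(s)\cap V'_j$ of size $a_{sj}+\zeta^2n$, one for each heavy seed $s$. For every $j$, call the rest of $V'_j$ its *pool*. We embed each vertex within its assigned cluster as follows.

- Link roots, tails and the exceptional link go into buffers. A link root is restricted to the neighbourhood of the seed above. Even vertices of a tail or of the exceptional link are restricted to the neighbourhood of the seed below.
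- Roots of terminal shrubs of heavy seeds go into their private sets.
- All other vertices go into pools. Roots of terminal shrubs of light seeds are restricted to the neighbourhood of their seed.

Only $O(\beta k)$ buffer vertices are used. By the bound on cluster loads, each pool always has at least $\varepsilon n/30$ free vertices.

Each component thus has at most five target sets. It can be embedded whenever each has at least $\zeta^2n$ free vertices. To do so, proceed top-down, always choosing a vertex that sees at least $\alpha\zeta^2n/2$ initially free vertices in each adjacent target set. Regularity excludes at most $4\rho n$ candidates, and the component itself uses at most $\beta k$ more.

In this way embed all links, and all terminal shrubs of heavy seeds rooted in good clusters. Then embed terminal shrubs of light seeds rooted in good clusters, for as long as some remaining shrub has a seed seeing an $\alpha/2$ fraction of the free part of its root's pool.

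By (G2), when this stops, the unembedded terminal shrubs have at most $(\zeta^{1/5}+3\sqrt\zeta)k$ vertices in total. Every vertex of $G$ has at least $\varepsilon k/50$ neighbours in $V^*$, so these shrubs embed greedily there. Thus $T\subseteq G$. This contradiction proves Theorem 1. ∎

## 5. The second-neighbourhood conjecture is false

Let $N^2(x)$ be the set of vertices other than $x$ that share a neighbour with $x$. Besomi, Pavez-Signé and Stein [1] conjectured that $\delta(G)\ge k/2$, together with a vertex $x$ satisfying $|N(x)|,|N^2(x)|\ge4k/3$, forces every tree with $k$ edges. This fails even asymptotically.

**Proposition 14.** *For every large $k$ divisible by $140$, there is a graph with minimum degree at least $0.55k$ and a vertex $x$ with $|N(x)|,|N^2(x)|\ge1.4k$ that omits a tree with $k$ edges.*

*Proof.* Take two disjoint complete bipartite graphs with sides $A_i,B_i$, where $|A_i|=0.7k$ and $|B_i|=0.55k$. Join $x$ to $A_1\cup A_2$. Join each vertex of $A_1\cup A_2$ by one edge to its own new clique of order $0.55k+1$. The degree conditions hold.

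Let $T$ have a root with seven children, each having $k/7-1$ leaf children. Consider the image of the root in an embedding.

- If it is $x$ or lies in some $B_i$, four children lie in the same $A_i$. Their $4k/7-4$ leaves have at most $0.55k+5$ possible images.
- If it lies in $A_i$, five children lie in $B_i$. Their $5k/7-5$ leaves have at most $0.7k$ possible images.
- If it lies in a clique, so do six children. Their $6k/7-6$ leaves have at most $0.55k+2$ possible images.

Each case is impossible for large $k$. ∎
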